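\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Om}{\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\data}{\mathrm{data}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[A sharp weighted estimate for quasilinear equations]
{A sharp global gradient weighted estimate below the natural exponent
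for quasilinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weighted gradient estimates for equations of $p$-Laplace type in Reifenberg flat domains are proved for all exponents $q>r_*$ and all $A_{q/r_*}$ weights, where $r_*<p$ is explicit and independent of the dimension. For the $p$-Laplacian, $r_*$ is the exponent of the counterexamples of Colombo--Tione and Schikorra, and neither the range of $q$ nor the Muckenhoupt class can be enlarged.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks for which exponents $q$ and which Muckenhoupt weights $w$ the bound
\begin{equation}\label{bound}
\int_\Om|\nabla u|^q w\,dx\le C\int_\Om|\bff|^q w\,dx
\end{equation}
holds for solutions of
\begin{equation}\label{pde}
\left\{\begin{array}{rcll}
\dv\cA(x,\nabla u)&=&\dv(|\bff|^{p-2}\bff)&\text{in }\Om,\\
u&=&0&\text{on }\partial\Om,
\end{array}\right.
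\end{equation}
where $p>1$ and $\Om\subset\RR^n$, $n\ge2$, is a bounded domain. Adimurthi and Phuc \cite{AP} proved \eqref{bound} for $q\ge p$ and $w\in A_{q/p}$. We show that $p$ can be replaced in both places by an explicit smaller number, which for the $p$-Laplacian is the smallest possible.

We work under the structural assumptions of \cite{AP}. The map $\cA:\RR^n\times\RR^n\to\RR^n$ is measurable in $x$, continuous in $\xi$, and of class $C^1$ in $\xi\ne0$, with $\cA(x,0)=0$. There are $\Lambda_0,\Lambda_1>0$ such that, for a.e.\ $x$ and all $(\xi,\eta)\neq(0,0)$,
\begin{align}
(\cA(x,\xi)-\cA(x,\eta))\cdot(\xi-\eta)&\ge\Lambda_0(|\xi|^2+|\eta|^2)^{\frac{p-2}2}|\xi-\eta|^2,\label{mono}\\
|\cA(x,\xi)-\cA(x,\eta)|&\le\Lambda_1(|\xi|^2+|\eta|^2)^{\frac{p-2}2}|\xi-\eta|.\label{lip}
\end{align}
A \emph{very weak solution} of \eqref{pde} is a distributional solution that belongs to $W^{1,r}_0(\Om)$ for some $r>\max\{1,p-1\}$.

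For a ball $B$, let $\overline{\cA}_B(\xi)=\fint_B\cA(x,\xi)\,dx$ and
\[
\Upsilon(\cA,B)(x)=\sup_{\xi\ne0}\frac{|\cA(x,\xi)-\overline{\cA}_B(\xi)|}{|\xi|^{p-1}}.
\]

\begin{definition}
The map $\cA$ satisfies the $(\ga,R_0)$-BMO condition if
\[
[\cA]^{R_0}:=\sup_{y\in\RR^n,\ 0<R\le R_0}\fint_{B_R(y)}\Upsilon(\cA,B_R(y))\,dx\le\ga.
\]
\end{definition}

By H\"older's inequality, this is implied by the condition used in \cite{AP}, which involves a higher power of $\Upsilon$.

\begin{definition}
The domain $\Om$ is $(\ga,R_0)$-Reifenberg flat if to each $z\in\partial\Om$ and $R\in(0,R_0]$ there corresponds a unit vector $e$ with
\[
\{x\in B_R(z):(x-z)\cdot e>\ga R\}\subset B_R(z)\cap\Om\subset\{x:(x-z)\cdot e>-\ga R\}.
\]
\end{definition}

The critical exponent depends on how far $\cA$ is from the $p$-Laplacian, up to a linear change of variables. For $K\ge1$ let
\[
\cC_K=\{(\xi,\eta)\in\RR^n\times\RR^n:\ \xi\cdot\eta\ge|\xi|^p,\ |\eta|\le K|\xi|^{p-1}\}.
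\]

\begin{definition}\label{distortion}
The map $\cA$ has distortion at most $K$ if for a.e.\ $x$ there is a symmetric positive definite matrix $P=P(x)$ such that $(P\xi,P^{-1}\cA(x,\xi))\in\cC_K$ for all $\xi\in\RR^n$.
\end{definition}

This is not an extra assumption. Under \eqref{mono}--\eqref{lip} one can always take $K=\Lambda_1/\Lambda_0$ and $P=\Lambda_0^{1/p}I$. For the model operators
\[
\cA(x,\xi)=(A(x)\xi\cdot\xi)^{\frac{p-2}2}A(x)\xi,
\]
with $A$ symmetric and uniformly elliptic, one can take $K=1$ and $P=A^{1/2}$.

Now put
\begin{equation}\label{rstar}
\begin{aligned}
\kappa=\kappa(p,K)&=\inf_{\beta>0}\ \sup_{(\xi,\eta)\in\cC_K}\big(|\xi-\beta\eta|-\beta\,\xi\cdot\eta\big),\\
r_*=r_*(p,K)&=\frac p2+\sqrt{\frac{p^2}4-\frac{p-1}{1+\kappa}}.
\end{aligned}
\end{equation}
These numbers do not depend on $n$. Clearly $\kappa\ge0$. If $\beta=K^{1-p}$ and $|\xi|=K\tau$, the expression under the supremum is at most $K(\tau+\tau^{p-1}-\tau^p)\le K$. Hence $\kappa\le K$ and
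\[
\max\{1,p-1\}\le r_*<p-\frac{p-1}{p(1+K)}.
\]

As usual, $w\in A_a$, $1<a<\infty$, means that
\[
[w]_a=\sup_B\Big(\fint_Bw\,dx\Big)\Big(\fint_Bw^{-\frac1{a-1}}\,dx\Big)^{a-1}<\infty,
\]
and for $a=1$ the second factor is replaced by $\|w^{-1}\|_{L^\infty(B)}$. We write $w(E)=\int_Ew\,dx$. For $0<q<\infty$, $0<t\le\infty$ and $0<\theta\le n$, the weighted Lorentz space and the Lorentz--Morrey space are given by the quasinorms
\begin{align*}
\|h\|_{L_w(q,t)(\Om)}&=\big\|\la\,w(\{x\in\Om:|h(x)|>\la\})^{1/q}\big\|_{L^t((0,\infty),\,d\la/\la)},\\
\|h\|_{\mathcal L^\theta(q,t)(\Om)}&=\sup_{z\in\Om,\ 0<R\le\diam\Om}R^{\frac{\theta-n}q}\|h\|_{L(q,t)(B_R(z)\cap\Om)},
\end{align*}
where the weight is omitted when $w\equiv1$. The choice $t=q$ gives $L^q_w(\Om)$.

The main result is the following. Here and below, $\data=(n,p,\Lambda_0,\Lambda_1,K)$.

\begin{theorem}\label{main}
Let $\cA$ satisfy \eqref{mono}--\eqref{lip} and have distortion at most $K$, and let $r_*=r_*(p,K)$. Let $q,r\in(r_*,\infty)$, $t\in(0,\infty]$, and $w\in A_{q/r_*}$ with $[w]_{q/r_*}\le\omega$. There is $\ga=\ga(\data,q,r,\omega)>0$ with the following property. If $\Om$ is $(\ga,R_0)$-Reifenberg flat and $[\cA]^{R_0}\le\ga$, then every very weak solution $u\in W^{1,r}_0(\Om)$ of \eqref{pde} satisfies
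\[
\|\nabla u\|_{L_w(q,t)(\Om)}\le C\|\bff\|_{L_w(q,t)(\Om)},
\]
where $C=C(\data,q,r,t,\omega,\diam(\Om)/R_0)$.
\end{theorem}

The main theorem of \cite{AP} is the case $r=p$, $q\ge p$, $w\in A_{q/p}$; for $q>p$ see also \cite{MP}. Thus Theorem \ref{main} enlarges the range of $q$, the class of weights for each $q$, and the class of solutions. Unweighted estimates for $q$ slightly below $p$ go back to \cite{IS,Le}; see also \cite{AP2}. Bul\'i\v cek and Schwarzacher \cite{BS} obtained an $L^p$ estimate for weights that are small negative powers of a maximal function of the datum. When $p=2$ and the operator is linear or asymptotically linear, the full class $A_q$ is known to be admissible \cite{AMP,BDS}. For other nonlinear operators this may fail even when $p=2$ \cite{SV}.

Power weights give the next estimate, which in \cite{AP} is proved for $q>p-\delta$ with a small $\delta$ depending on a lower bound for $\theta$.

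\begin{corollary}\label{morrey}
Let $\cA,q,r,t$ be as in Theorem \ref{main} and let $0<\theta\le n$. Then the conclusion of that theorem holds with $\mathcal L^\theta(q,t)(\Om)$ in place of $L_w(q,t)(\Om)$, the constants depending on $\theta$ instead of $\omega$.
\end{corollary}

We next turn to the $p$-Laplacian $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$. Iwaniec \cite{I} conjectured that \eqref{bound} holds with $w\equiv1$ for all $q>\max\{1,p-1\}$. The stronger bound with $q=p$ and $w\in A_{p/(p-1)}$ was proposed in \cite{AP}. Adapting a construction of Colombo and Tione \cite{CT}, Schikorra \cite{S} showed that, for $n=2$ and $p\ne2$, the unweighted bound fails when $\max\{1,p-1\}<q<r_p$, where
\begin{equation}\label{rp}
r_p=\sup_{b>0}\Big(\frac{p-1}{1+b^{p-1}}+\frac b{1+b}\Big).
\end{equation}
He asked whether it holds for all $q>r_p$. The next theorem, proved in the Appendix, answers this question affirmatively in every dimension and identifies the optimal Muckenhoupt class.

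\begin{theorem}\label{sharp}
Let $p\ne2$ and $n\ge2$.

{\rm(i)} We have $r_*(p,1)=r_p$. This number is the unique root in the interval $(\max\{1,p-1\},p)$ of
\begin{equation}\label{root}
\Big(\frac r{p-r}\Big)^p=\Big(\frac{r-1}{r-p+1}\Big)^{p-2}.
\end{equation}

{\rm(ii)} Let $\Om=B_1$, $\cA(x,\xi)=|\xi|^{p-2}\xi$, $q>0$ and $a\ge1$. Then \eqref{bound} holds for all solutions $u\in W^{1,p}_0(\Om)$ of \eqref{pde} and all $w\in A_a$, with $C$ depending on $w$ only through an upper bound for $[w]_a$, if and only if
\[
q>r_p\qquad\text{and}\qquad a\le q/r_p.
\]
\end{theorem}

For example, $r_3=2.0899\ldots$. For $p=2$ one has $r_*(2,1)=1$, which is the classical linear range. We do not claim that $r_*(p,K)$ is optimal when $K>1$.

The same exponent governs the question of Iwaniec and Sbordone \cite{IS} on the regularity of very weak solutions.

\begin{theorem}\label{regularity}
Let $p\neq2$ and $s>r_p$. If $u\in W^{1,s}_{\rm loc}(\Om)$ and $\Delta_pu=0$ in the sense of distributions, then $u\in W^{1,p}_{\rm loc}(\Om)$.
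\end{theorem}

For $s$ close to $p$ this is due to \cite{IS,Le}, and quantitative ranges involving a dimensional constant appear in \cite{SS}. For counterexamples below $r_p$, see \cite{CT} and \cite[Appendix A]{KMSX}.

All of these results rest on an inequality for div-curl pairs, Theorem \ref{divcurl}. Its proof owes two ideas to recent work. The first is to truncate by means of an obstacle problem (partial balayage), as Ouyang, Spector and Stockdale \cite{OSS} did for the Riesz transforms. The second is to combine a truncation with a null Lagrangian and a sign inequality, as in the computation of the norm of the Beurling--Ahlfors transform by Agazzi et al.\ \cite{Ag}. Indeed, the case $k=1$ of Proposition \ref{qc} is a div-curl form of \cite[Theorem 1]{Ag} at the zero matrix. That paper uses a different truncation, and it announces extensions to higher dimensions and to other integrands.

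When $p\ne2$, the gradient and the flux scale differently, so the combination of them that must be truncated changes with the level. The new step here is to perform these truncations successively, from the top level down. Lemma \ref{nested} shows that nothing is lost in doing so. The passage to weighted estimates then follows the level set method of Caffarelli and Peral \cite{CP}, as in \cite{MP,AP}.

\medskip
\noindent{\bf Notation:} The functions $u$ and $\bff$ are extended by zero outside $\Om$. We write $\langle h\rangle_{s,B}=(\fint_B|h|^s\,dx)^{1/s}$ and $\cM_sh(x)=\sup_{B\ni x}\langle h\rangle_{s,B}$, the supremum being over open balls, and $\cM=\cM_1$. The ball $LB$ is concentric with $B$ and has $L$ times its radius, and $B_R^+=B_R(0)\cap\{x_n>0\}$. By \emph{scaling} we mean passing to
\[
\frac{u(y+Rx)}{R\la},\qquad\frac{\bff(y+Rx)}\la,\qquad\frac{\cA(y+Rx,\la\xi)}{\la^{p-1}}.
\]
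This preserves the equation and all hypotheses, with $R_0/R$ in place of $R_0$.

\section{Div-curl estimates}\label{sec2}

We measure the distance to $\cC_K$ by
\[
g(\xi,\eta)=\min\big\{|\xi-\xi'|+|\eta-\eta'|^{\frac1{p-1}}:(\xi',\eta')\in\cC_K\big\}.
\]
This function is continuous and is bounded by $|\xi|+|\eta|^{1/(p-1)}$. It satisfies $g(\la\xi,\la^{p-1}\eta)=\la g(\xi,\eta)$ for $\la\ge0$. The aim of this section is the following inequality.

\begin{theorem}\label{divcurl}
Let $r_*<s<q\le p$ and $T>0$, and put $\psi_{q,T}(t)=\min\{t^q,T^{q-s}t^s\}$. Suppose that $v\in W^{1,s}(\RR^n)$ and $W\in L^{s/(p-1)}(\RR^n,\RR^n)$ have compact support and that $\dv W=0$. Then
\[
\int_{\RR^n}\psi_{q,T}(|\nabla v|)\,dx\le C(p,K,s,q)\int_{\RR^n}\psi_{q,T}\big(g(\nabla v,W)\big)\,dx.
\]
\end{theorem}

\subsection{Pointwise estimates}
Fix $s\in(r_*,p)$. Since $r_*(p-r_*)=(p-1)/(1+\kappa)$ and $r_*\ge p/2$, we have
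\begin{equation}\label{kappas}
\kappa<\frac{p-1}{s(p-s)}-1=\frac{(s-1)(s-p+1)}{s(p-s)}.
\end{equation}
The right-hand side is the limit, as $\rho\downarrow1$, of
\[
\kappa_\rho=\frac{(1-\rho^{1-s})(1-\rho^{p-1-s})}{(1-\rho^{-s})(\rho^{p-s}-1)}.
\]
We may therefore fix $\rho>1$, $\kappa'\in(\kappa,\kappa_\rho)$ and $\beta>0$ such that
\begin{equation}\label{oncone}
|\xi-\beta\eta|\le\kappa'+\beta\,\xi\cdot\eta\qquad\text{on }\cC_K.
\end{equation}
Let $\mu=(\kappa_\rho/\kappa')^{1/2}>1$. For $k\ge1$ set $\la_k=\rho^{k-1}$ and
\[
a_k=\la_k^{s-1},\qquad b_k=\beta\la_k^{s-p+1},\qquad c_k=\mu\beta\la_k^{s-p},\qquad d_k=\mu\kappa'\la_k^s.
\]
Set also $a_0=b_0=d_0=0$ and $c_0=c_1+a_1b_1/d_1$. The choices of $\mu$ and $c_0$ give
\begin{equation}\label{relation}
(c_{k-1}-c_k)(d_k-d_{k-1})=(a_k-a_{k-1})(b_k-b_{k-1}),\qquad k\ge1,
\end{equation}
and all four factors are positive. For $k\ge0$ define
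\[
F_k(\xi,\eta)=a_k\xi-b_k\eta,\qquad \Phi_k(\xi,\eta)=c_k\,\xi\cdot\eta+d_k-|F_k(\xi,\eta)|,
\]
and for $k\ge1$ define
\[
\sigma_k=a_k\frac{d_k-d_{k-1}}{a_k-a_{k-1}},\qquad\tau_k=b_k\frac{d_k-d_{k-1}}{b_k-b_{k-1}},\qquad m_k=\sigma_k+\tau_k.
\]
Then $m_1=2d_1$, while for $k\ge2$
\[
\frac{m_k}{d_k}=\frac{1-\rho^{-s}}{1-\rho^{1-s}}+\frac{1-\rho^{-s}}{1-\rho^{p-1-s}}\ge2
\]
does not depend on $k$. Consequently,
\begin{equation}\label{decrease}
\text{the sequences }(a_k/m_k)_{k\ge1}\text{ and }(b_k/m_k)_{k\ge1}\text{ decrease to }0.
\end{equation}

\begin{lemma}\label{nested}
Let $j\ge1$. If $|F_j|\le m_j$ and $\Phi_{j-1}<\Phi_j$ at a point $(\xi,\eta)$, then $|F_k|<m_k$ at that point for every $k\ge j$.
\end{lemma}

\begin{proof}
Write $X=a_j\xi$, $Y=b_j\eta$, $F=X-Y$, $\sigma=\sigma_j$, $\tau=\tau_j$ and $h=(c_{j-1}-c_j)/(a_jb_j)$. By \eqref{relation},
\[
\frac{a_{j-1}}{a_j}=1-h\tau,\qquad\frac{b_{j-1}}{b_j}=1-h\sigma,\qquad d_j-d_{j-1}=h\sigma\tau.
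\]
Thus
\[
\Phi_j-\Phi_{j-1}=h(\sigma\tau-X\cdot Y)+|(1-h\tau)X-(1-h\sigma)Y|-|F|.
\]
This is symmetric under $(X,\sigma)\leftrightarrow(Y,\tau)$, so we may assume that $\sigma\ge\tau$. The vector in the middle term equals $(1-h\sigma)F+h(\sigma-\tau)X$, and $1-h\sigma\ge0$. The triangle inequality and the hypothesis therefore give
\begin{equation}\label{key}
0<\sigma\tau-X\cdot Y-\sigma|F|+(\sigma-\tau)|X|.
\end{equation}
Inserting $X\cdot Y\ge|X|^2-|X||F|$, we obtain
\[
0<(\sigma-|X|)(\tau+|X|-|F|).
\]
The two factors have sum $m_j-|F|\ge0$, so both are positive. Hence $|X|<\sigma$ and $|F|<m_j$. Next we insert $|X|<\sigma$ and $X\cdot Y\ge|Y|^2-|Y||F|$ in \eqref{key}, and find
\[
0<(\sigma-|Y|)(\sigma+|Y|-|F|).
\]
These factors have sum $2\sigma-|F|\ge0$, so $|Y|<\sigma$.

The four vectors $0$, $X/m_j$, $-Y/m_j$ and $(X-Y)/m_j$ thus lie in the open unit ball. By \eqref{decrease}, $F_k/m_k=(\theta X-\theta'Y)/m_j$ with $\theta,\theta'\in(0,1]$. This is a convex combination of the four vectors.
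\end{proof}

\begin{lemma}\label{lower}
Let $\psi(t)=\min\{t^p,t^s\}$. There are $c,C>0$, depending only on $p,K,s$, such that for all $k\ge0$
\[
\Phi_k(\xi,\eta)\ge c\,\psi(|\xi|)-C\,\psi(g(\xi,\eta))\qquad\text{whenever }|F_{k+1}(\xi,\eta)|\le m_{k+1}.
\]
\end{lemma}

\begin{proof}
Write $g=g(\xi,\eta)$ and $z=|\xi|+|\eta|^{1/(p-1)}$. We claim that, for a small $\ep_0>0$ and arbitrary $(\xi,\eta)$,
\begin{equation}\label{near}
\Phi_1\ge c(1+z)^p\ \text{ if }g\le\ep_0(1+z),\qquad\Phi_0\ge cz^p\ \text{ if }g\le\ep_0z.
\end{equation}
For the first bound, let $(\xi',\eta')\in\cC_K$ attain the minimum in the definition of $g$. If $\ep_0$ is small, then $1+|\xi'|$ is comparable to $1+z$. By \eqref{oncone}, $\Phi_1(\xi',\eta')\ge(\mu-1)(\kappa'+\beta|\xi'|^p)$, while
\[
|\Phi_1(\xi,\eta)-\Phi_1(\xi',\eta')|\le C(\ep_0+\ep_0^{p-1})(1+z)^p.
\]
This proves the first bound. The second follows in the same way from $\Phi_0(\xi',\eta')\ge c_0|\xi'|^p$.

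Now assume that $|F_{k+1}|\le m_{k+1}$. Since $4a_{k+1}b_{k+1}\,\xi\cdot\eta\ge-|F_{k+1}|^2$, we have
\begin{equation}\label{product}
\xi\cdot\eta\ge-C\la_{k+1}^p.
\end{equation}

Let $k\ge1$, and note that $\Phi_k(\xi,\eta)=\la_k^s\Phi_1(\xi/\la_k,\eta/\la_k^{p-1})$. If $g\le\ep_0(\la_k+z)$, then \eqref{near} gives
\[
\Phi_k\ge c\la_k^{s-p}(\la_k+z)^p\ge cz^s\ge c\,\psi(|\xi|).
\]
If $g>\ep_0(\la_k+z)$, then \eqref{product} and $\la_k\ge1$ give
\[
\Phi_k\ge-C(\la_k+z)^s=-C\psi(\la_k+z)\ge-C\psi(g).
\]
In this case also $\psi(|\xi|)\le C\psi(g)$, so the assertion follows.

Let $k=0$. If $g\le\ep_0z$, we use \eqref{near}. Otherwise \eqref{product} gives $\Phi_0\ge-C\min\{z^p,1\}\ge-C\psi(g)$, and again $\psi(|\xi|)\le C\psi(g)$.
\end{proof}

\subsection{Integral estimates}
Let $\TT$ be a flat $n$-dimensional torus. The next lemma is a vector-valued, second order form of the obstacle decomposition used in \cite{OSS}. We claim no novelty for it and include the short proof.

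\begin{lemma}\label{obstacle}
Let $F\in L^2(\TT,\RR^n)$ have mean zero and let $m>0$. There is $V\in W^{2,2}(\TT,\RR^n)$ such that $F'=F+\Delta V$ satisfies
\[
|F'|\le m\ \text{ a.e.},\qquad|F'|=m\ \text{ a.e.\ on }\{V\ne0\},\qquad\int_\TT|F'|\,dx\le\int_\TT|F|\,dx.
\]
\end{lemma}

\begin{proof}
For $0<\ep\le1$ let $j_\ep(y)=(\ep^2+|y|^2)^{1/2}$. Since $F$ has mean zero, Poincar\'e's inequality shows that the convex functional
\[
\int_\TT\Big(\tfrac12|\nabla V|^2+m\,j_\ep(V)-F\cdot V\Big)\,dx
\]
is coercive on $W^{1,2}(\TT,\RR^n)$, uniformly in $\ep$. Its minimizers $V_\ep$ are thus bounded in $W^{1,2}$. They satisfy
\[
F+\Delta V_\ep=F'_\ep:=m\,V_\ep/j_\ep(V_\ep).
\]
As $|F'_\ep|\le m$, they are also bounded in $W^{2,2}$.

Test the equation with $V_\ep/j_\delta(V_\ep)=(\nabla j_\delta)(V_\ep)$. Since $j_\delta$ is convex, the term containing $\Delta V_\ep$ is nonpositive. Hence $\int|F'_\ep|\,|V_\ep|/j_\delta(V_\ep)\le\int|F|$, and letting $\delta\to0$ gives $\int|F'_\ep|\le\int|F|$.

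Along a sequence $\ep\to0$ we have $V_\ep\to V$ weakly in $W^{2,2}$ and a.e. Then $F'_\ep\to F'=F+\Delta V$ weakly in $L^2$, and $F'_\ep\to mV/|V|$ a.e.\ on $\{V\ne0\}$. The three assertions follow.
\end{proof}

Define functions $U_k$ on $\RR^n\times\RR^n$ by $U_0=\Phi_0$ and
\[
U_k=\begin{cases}\min\{\Phi_k,U_{k-1}\}&\text{where }|F_k|\le m_k,\\ \Phi_k&\text{where }|F_k|>m_k.\end{cases}
\]
They are Borel functions of at most quadratic growth. Call a pair $(E,W)$ \emph{admissible} if $E=\nabla v$ with $v\in W^{1,2}(\TT)$, and $W\in L^2(\TT,\RR^n)$ has zero divergence and mean zero. Every admissible pair satisfies $\int_\TT E\cdot W\,dx=0$.

\begin{proposition}\label{qc}
For every $k\ge0$ and every admissible pair $(E,W)$,
\[
\int_\TT U_k(E,W)\,dx\le0.
\]
\end{proposition}

\begin{proof}
The case $k=0$ was just noted. Let $k\ge1$ and assume the result for $k-1$. We first observe that
\begin{equation}\label{onboundary}
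\Phi_k\le U_{k-1}\qquad\text{on }\{|F_k|=m_k\}.
\end{equation}
Indeed, at such a point Lemma \ref{nested} shows that, for each $1\le j\le k$, either $|F_j|>m_j$ or $\Phi_j\le\Phi_{j-1}$. By induction on $j$ we get $U_j=\Phi_j$ there for all $j\le k$, and then $\Phi_k\le\Phi_{k-1}=U_{k-1}$.

Apply Lemma \ref{obstacle} to $F=F_k(E,W)$ with $m=m_k$, and put
\[
E'=E+a_k^{-1}\nabla\dv V,\qquad W'=W+b_k^{-1}(\nabla\dv V-\Delta V).
\]
The pair $(E',W')$ is admissible and $F_k(E',W')=F'$. Let $S=\{V\ne0\}$. The second derivatives of $V$ vanish a.e.\ outside $S$, so $(E',W')=(E,W)$ a.e.\ there. It follows that
\[
\int_SE\cdot W\,dx=\int_SE'\cdot W'\,dx,\qquad\int_S|F'|\,dx\le\int_S|F|\,dx.
\]
Using $U_k\le\Phi_k$, these two relations, and \eqref{onboundary}, we get
\[
\int_SU_k(E,W)\,dx\le\int_S\Phi_k(E',W')\,dx\le\int_SU_{k-1}(E',W')\,dx.
\]
Almost everywhere outside $S$ we have $|F|=|F'|\le m_k$, and so $U_k(E,W)\le U_{k-1}(E',W')$. Therefore $\int_\TT U_k(E,W)\le\int_\TT U_{k-1}(E',W')\le0$.
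\end{proof}

\begin{proof}[Proof of Theorem \ref{divcurl}]
First let $q=p$. By homogeneity we may take $T=1$, so that $\psi_{p,T}=\psi$. Both integrands are continuous functions of $(\nabla v,W)$ bounded by $C(|\nabla v|^s+|W|^{s/(p-1)})$. After mollification we may thus assume that $v$ and $W$ are smooth. Since $W_i=\dv(x_iW)$ has integral zero, $(\nabla v,W)$ is an admissible pair on a large torus.

By \eqref{decrease}, there is $J$ such that $|F_{J+1}(\nabla v,W)|\le m_{J+1}$ everywhere. By the definition of $U_J$, at each point we then have $U_J(\nabla v,W)=\Phi_k(\nabla v,W)$ for some $0\le k\le J$ with $|F_{k+1}(\nabla v,W)|\le m_{k+1}$. Lemma \ref{lower} and Proposition \ref{qc} give
\[
\int_\TT\big(c\,\psi(|\nabla v|)-C\,\psi(g(\nabla v,W))\big)\,dx\le\int_\TT U_J(\nabla v,W)\,dx\le0.
\]
This is the assertion for $q=p$. The case $q<p$ follows by integration, because $\psi_{q,T}(t)$ is comparable to $\int_0^T\psi_{p,\la}(t)\la^{q-p-1}\,d\la$, with constants depending only on $p,q,s$.
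\end{proof}

\section{Local difference estimates}

In this section we show that, when the datum is small, a very weak solution is locally close to a Lipschitz function. The exponent $s\in(r_*,p)$ is fixed throughout.

\subsection{Interior estimates}
The first lemma recovers the natural exponent, up to an error that is small in $L^s$.

\begin{lemma}\label{split}
Let $u_j\in W^{1,s}(B_4)$, and let $H_j,G_j$ be vector fields such that $(\nabla u_j,H_j)\in\cC_K$ a.e.\ and $\dv(H_j-G_j)=0$ in $B_4$. Suppose that
\[
\limsup_{j\to\infty}\|\nabla u_j\|_{L^s(B_4)}\le M,\qquad G_j\to0\ \text{ in }L^{\frac s{p-1}}(B_4).
\]
Then there are $v_j\in W^{1,p}(B_2)$ such that
\[
\limsup_{j\to\infty}\|\nabla v_j\|_{L^p(B_2)}\le C(n,p,K,s,M),\qquad\nabla u_j-\nabla v_j\to0\ \text{ in }L^s(B_2).
\]
\end{lemma}

\begin{proof}
Say that a sequence $h_j$ is \emph{of type $q$} on a ball $D$ if $|h_j|\le h_j'+h_j''$, where $h_j',h_j''\ge0$ satisfy $\limsup\|h_j'\|_{L^q(D)}\le C(n,p,K,s,M)$ and $h_j''\to0$ in $L^s(D)$. By assumption, $\nabla u_j$ is of type $s$ on $B_4$.

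Suppose that $\nabla u_j$ is of type $q\in[s,p)$ on $D\subset B_4$. We show that it is of type $\bar q=\min\{p,nq/(n-1)\}$ on a smaller concentric ball $D'$. Choose $0\le\zeta\le1$ with $\zeta,\zeta^{p-1}\in C_c^1(D)$ and $\zeta=1$ on $D'$. Subtract from $u_j$ its mean over $D$.

The function $(H_j-G_j)\cdot\nabla\zeta^{p-1}$ has integral zero. Bogovski\u\i's formula \cite[Section III.3]{Ga} gives a field $Z_j\in W^{1,s/(p-1)}_0(D,\RR^n)$ whose divergence is this function. Put $Ih(x)=\int_D|h(y)|\,|x-y|^{1-n}\,dy$. The bound for Bogovski\u\i's kernel and \cite[Lemma 7.16]{GT} give
\[
|Z_j|\le C\,I(|\nabla u_j|^{p-1}+|G_j|),\qquad|u_j|\le C\,I(\nabla u_j).
\]
For every $a>1$, $I$ is bounded from $L^a(D)$ to $L^{na/(n-1)}(D)$ \cite[Lemma 7.12]{GT}. Since $s>\max\{1,p-1\}$, both $u_j$ and $|Z_j|^{1/(p-1)}$ are of type $\bar q$ on $D$.

Let $E_j=\nabla(\zeta u_j)$ and $W_j=\zeta^{p-1}(H_j-G_j)-Z_j$, extended by zero. Then $\dv W_j=0$ in $\RR^n$. Because $(\zeta\nabla u_j,\zeta^{p-1}H_j)\in\cC_K$, we have
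\[
g(E_j,W_j)\le C\big(|u_j|+|G_j|^{\frac1{p-1}}+|Z_j|^{\frac1{p-1}}\big)\chi_D.
\]
Thus $g(E_j,W_j)$ is of type $\bar q$, say with majorant $g_j'+g_j''$. Choose $T_j\to\infty$ so slowly that $T_j^{\bar q-s}\|g_j''\|_{L^s}^s\to0$. Theorem \ref{divcurl} yields
\begin{multline*}
\int_{\{|E_j|\le T_j\}}|E_j|^{\bar q}\,dx+T_j^{\bar q-s}\int_{\{|E_j|>T_j\}}|E_j|^s\,dx\\
\le C\|g_j'\|_{L^{\bar q}}^{\bar q}+CT_j^{\bar q-s}\|g_j''\|_{L^s}^s.
\end{multline*}
Hence $E_j'=E_j\chi_{\{|E_j|\le T_j\}}$ satisfies $\limsup\|E_j'\|_{L^{\bar q}}\le C$, and $E_j-E_j'\to0$ in $L^s$. In particular, $\nabla u_j$ is of type $\bar q$ on $D'$.

We reach $\bar q=p$ after a number of steps that depends only on $n,p,s$. Take equally spaced radii, with $D'=B_2$ at the last step. The projection $\Pi=\nabla\Delta^{-1}\dv$ onto gradients is bounded on $L^p(\RR^n)$ and on $L^s(\RR^n)$, and $\Pi E_j=E_j$. It remains to define $v_j$ by $\nabla v_j=\Pi E_j'$, with $E_j'$ from the last step.
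\end{proof}

\begin{proof}[Proof of Theorem \ref{regularity}]
We may assume that $s<p$ and, by scaling, that $B_4\Subset\Om$. By Theorem \ref{sharp}(i), $s>r_*(p,1)$. Apply Lemma \ref{split} with $K=1$, $u_j=u$, $H_j=|\nabla u|^{p-2}\nabla u$ and $G_j=0$. Then $\nabla u$ is the limit in $L^s(B_2)$ of a sequence bounded in $L^p(B_2)$, so it belongs to $L^p(B_2)$.
\end{proof}

We shall use the Lipschitz truncation of Acerbi and Fusco in the following form.

\begin{lemma}[\cite{AF,DMS}]\label{truncation}
Let $D$ be a bounded open set such that $|B_R(x)\setminus D|\ge c|B_R|$ for some $c>0$, all $x\in\partial D$ and all $0<R\le\diam D$. Let $\phi\in W^{1,a}_0(D)$, $a>1$, and $\la>0$. There is a Lipschitz function $\phi^\la$ on $\RR^n$, vanishing outside $D$, such that $|\nabla\phi^\la|\le C(n,c)\la$ a.e., and $\nabla\phi^\la=\nabla\phi$ a.e.\ on $\{\cM(\nabla\phi)\le\la\}$.
\end{lemma}

Any Lipschitz function $\varphi$ that vanishes outside $D$ may be tested against a divergence free field in $L^1(D)$. To see this, approximate it by the compactly supported functions $(|\varphi|-\delta)_+\operatorname{sign}\varphi$.

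\begin{lemma}\label{interior}
Let $\ba_j=\ba_j(\xi)$ be maps independent of $x$ that satisfy the structural assumptions on $\cA$, including \eqref{mono}--\eqref{lip}, and whose graphs lie in $\cC_K$. Let $u_j\in W^{1,s}(B_4)$ solve $\dv\ba_j(\nabla u_j)=\dv G_j$ in $B_4$, where
\[
\limsup_{j\to\infty}\|\nabla u_j\|_{L^s(B_4)}\le M,\qquad G_j\to0\ \text{ in }L^{\frac s{p-1}}(B_4).
\]
Then $(|\nabla u_j|-N_0)_+\to0$ in $L^s(B_1)$ for a constant $N_0=N_0(\data,s,M)$.
\end{lemma}

\begin{proof}
Let $v_j$ be given by Lemma \ref{split} with $H_j=\ba_j(\nabla u_j)$. Let $h_j\in v_j+W^{1,p}_0(B_2)$ be the weak solution of $\dv\ba_j(\nabla h_j)=0$. The interior gradient bound \cite{T} and the energy estimate give, for large $j$,
\begin{equation}\label{gradbound}
\|\nabla h_j\|_{L^\infty(B_1)}\le C\|\nabla h_j\|_{L^p(B_2)}\le C\|\nabla v_j\|_{L^p(B_2)}\le N_0.
\end{equation}
The functions $\phi_j=v_j-h_j$ are bounded in $W^{1,p}_0(B_2)$. It suffices to show that $\nabla\phi_j\to0$ in measure. For then $\nabla\phi_j\to0$ in $L^s(B_2)$, and hence $\nabla u_j-\nabla h_j\to0$ in $L^s(B_2)$.

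In $B_2$ we have
\[
\dv\big(\ba_j(\nabla v_j)-\ba_j(\nabla h_j)\big)=\dv\tilde G_j,\qquad\tilde G_j=G_j+\ba_j(\nabla v_j)-\ba_j(\nabla u_j).
\]
By \eqref{lip}, $|\ba_j(\xi)-\ba_j(\eta)|\le C|\xi-\eta|^\alpha(|\xi|+|\eta|)^{p-1-\alpha}$ with $\alpha=\min\{1,p-1\}$. Since $s>p-1$, it follows that $\tilde G_j\to0$ in $L^1(B_2)$.

Choose $L_j\to\infty$ with $L_j^2\|\tilde G_j\|_{L^1}\to0$. The functions $\cM(\nabla\phi_j)$ are bounded in $L^p(\RR^n)$. Hence, as in \cite{DMS}, there are levels $t_j\in[L_j,L_j^2]$ such that $O_j=\{\cM(\nabla\phi_j)>t_j\}$ satisfies $t_j^p|O_j|\le C/\log L_j$. We test the equation with the truncation of $\phi_j$ at level $t_j$. By \eqref{mono} and H\"older's inequality,
\[
\int_{B_2\setminus O_j}(|\nabla v_j|^2+|\nabla h_j|^2)^{\frac{p-2}2}|\nabla\phi_j|^2\,dx\le Ct_j\|\tilde G_j\|_{L^1}+Ct_j|O_j|^{1/p}\longrightarrow0.
\]
Since $|O_j|\to0$ and $\nabla v_j,\nabla h_j$ are bounded in $L^p$, this gives $\nabla\phi_j\to0$ in measure.
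\end{proof}

\subsection{Boundary estimates}
A flat boundary is handled by reflection.

\begin{lemma}\label{flat}
Lemma \ref{interior} remains true with $B_4^+$ and $B_1^+$ in place of $B_4$ and $B_1$, provided that $u_j$ has zero trace on $B_4\cap\{x_n=0\}$.
\end{lemma}

\begin{proof}
Write $x^*=(x_1,\dots,x_{n-1},-x_n)$ and $H_j=\ba_j(\nabla u_j)$. For $x_n<0$ set
\[
u_j(x)=-u_j(x^*),\qquad H_j(x)=-H_j(x^*)^*,\qquad G_j(x)=-G_j(x^*)^*.
\]
The set $\cC_K$ is invariant under orthogonal maps acting on both components, so $(\nabla u_j,H_j)\in\cC_K$ a.e.\ in $B_4$. For $\varphi\in C_c^\infty(B_4)$, testing the equation in $B_4^+$ with $\varphi(x)-\varphi(x^*)$ shows that $\dv(H_j-G_j)=0$ in $B_4$.

Apply Lemma \ref{split} and replace $v_j$ by its odd part in $x_n$, which has the same properties. Now repeat the proof of Lemma \ref{interior} in $B_2^+$. The functions $h_j$ vanish on the flat part of the boundary. Thus \eqref{gradbound} holds on half balls, by the boundary gradient bound of \cite{Li}.
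\end{proof}

We now return to \eqref{pde}. In the next proposition it is essential that $N$ does not depend on $\ep$.

\begin{proposition}\label{local}
Let $\cA$ be as in Theorem \ref{main} and let $r_*<s<s_1<p$. There are $L,N\ge1$, depending only on $\data$ and $s$, such that for each $\ep\in(0,1)$ one can find $\ga=\ga(\data,s,s_1,\ep)\in(0,1/2)$ with the following property.

Suppose that $\Om$ is $(\ga,R_0)$-Reifenberg flat, that $[\cA]^{R_0}\le\ga$, and that $u\in W^{1,s_1}_0(\Om)$ solves \eqref{pde}. If $B$ is a ball of radius at most $R_0/L$ and $\la>0$ satisfies
\[
\langle\nabla u\rangle_{s,LB}\le\la,\qquad\ep\langle\nabla u\rangle_{s_1,LB}\le\la,\qquad\langle\bff\rangle_{s,LB}\le\ga\la,
\]
then
\[
\fint_B(|\nabla u|-N\la)_+^s\,dx\le\ep\la^s.
\]
\end{proposition}

\begin{proof}
The matrices in Definition \ref{distortion} satisfy $|P\xi|^p\le\cA(x,\xi)\cdot\xi\le K|P\xi|^p$. Hence $\ell^{-1}|\xi|\le|P\xi|\le\ell|\xi|$ for some $\ell=\ell(\data)\ge1$. We take $L=64\ell^4$ and $N=\ell N_0$, where $N_0\geq1$ is specified below. By scaling we may assume that $B=B_1$ and $\la=1$.

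If the assertion fails for some $\ep$, there are counterexamples $\Om_j,\cA_j,u_j,\bff_j$ with $\ga_j\to0$. In particular, $B_1$ meets $\Om_j$. Let $\Upsilon_j=\Upsilon(\cA_j,B_L)$. Choose $x_j\in B_L$ with $\Upsilon_j(x_j)\le\ga_j$ at which the structural assumptions and Definition \ref{distortion} hold, and let $P_j$ be the corresponding matrix. Then
\[
\dv\cA_j(x_j,\nabla u_j)=\dv G_j\quad\text{in }\Om_j,\qquad|G_j|\le|\bff_j|^{p-1}+(\Upsilon_j+\ga_j)|\nabla u_j|^{p-1}.
\]
Here $\Upsilon_j\le2\Lambda_1$, $\Upsilon_j\to0$ in $L^1(B_L)$, and $\nabla u_j$ is bounded in $L^{s_1}(B_L)$. By H\"older's inequality, $G_j\to0$ in $L^{s/(p-1)}(B_L)$.

We shall use a change of variables $x=z_j+\mu T_jy$ that maps $B_5$ into $B_L$. Here $T_j=P_jQ_j$ with $Q_j$ orthogonal, and $\mu\in\{\ell,6\ell^3\}$. Put
\[
\hat u_j(y)=\mu^{-1}u_j(x),\qquad\hat G_j(y)=T_j^{-1}G_j(x),\qquad\ba_j(\xi)=T_j^{-1}\cA_j(x_j,T_j^{-\top}\xi).
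\]
Then $\dv\ba_j(\nabla\hat u_j)=\dv\hat G_j$ in the preimage of $\Om_j$. The graph of $\ba_j$ lies in $\cC_K$, and $\ba_j$ satisfies \eqref{mono}--\eqref{lip} with constants depending only on $\data$. Moreover, $\nabla\hat u_j$ is bounded in $L^{s_1}(B_5)$, and $\|\nabla\hat u_j\|_{L^s(B_5)}\le M$ with $M=M(\data,s)$ independent of $\ep$. Let $N_0$ be a constant for which Lemmas \ref{interior} and \ref{flat} hold with these parameters.

Since $|\nabla u_j|\le\ell|\nabla\hat u_j|$, we reach a contradiction if the image of $B_1$ contains $B_1$ and
\begin{equation}\label{goal}
(|\nabla\hat u_j|-N_0)_+\to0\quad\text{in }L^s(B_1).
\end{equation}
After passing to a subsequence, there are two cases.

\emph{Case 1: $B_{4\ell^2}\subset\Om_j$ for all $j$.} Take $z_j=0$, $\mu=\ell$ and $Q_j=I$. The image of $B_4$ lies in $\Om_j$, and that of $B_1$ contains $B_1$. Lemma \ref{interior} gives \eqref{goal}.

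\emph{Case 2: there are points $z_j'\in\partial\Om_j\cap B_{4\ell^2}$.} Let $\nu_j$ be the unit vector given by flatness at $z_j'$ with radius $L/2$. Let $\delta_j=\ga_jL/2$, which we may assume is at most $1$. Take $z_j=z_j'+\delta_j\nu_j$ and $\mu=6\ell^3$. Choose $Q_j$ so that $T_j^\top\nu_j$ points in the positive $y_n$ direction.

The image of $B_1$ contains $B_{6\ell^2}(z_j)\supset B_1$. The image of $B_5$ lies in $B_{30\ell^4}(z_j)\subset B_{L/2}(z_j')\subset B_L$. By flatness, the image of $B_5^+$ lies in $\Om_j$, and $\hat u_j=0$ a.e.\ in $B_5\cap\{y_n<-\delta_j\}$.

Let $\Sigma_j=\{(y',y_n):|y'|<4,\ |y_n|<\delta_j\}$. Poincar\'e's inequality on vertical segments and the bound in $L^{s_1}$ give
\begin{equation}\label{strip}
\delta_j^{-1}\|\hat u_j\|_{L^s(\Sigma_j)}\le2\|\nabla\hat u_j\|_{L^s(\Sigma_j)}\longrightarrow0.
\end{equation}
On $B_4^+$ define $\tilde u_j=\min\{1,y_n/\delta_j\}\hat u_j$. This function has zero trace on $\{y_n=0\}$ and equals $\hat u_j$ outside $\Sigma_j$. By \eqref{strip}, $\|\nabla\tilde u_j\|_{L^s(\Sigma_j\cap B_4^+)}\to0$. Hence
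\[
\dv\ba_j(\nabla\tilde u_j)=\dv\big(\hat G_j+\ba_j(\nabla\tilde u_j)-\ba_j(\nabla\hat u_j)\big)\quad\text{in }B_4^+,
\]
and the field on the right tends to zero in $L^{s/(p-1)}(B_4^+)$. Lemma \ref{flat}, applied to $\tilde u_j$, and \eqref{strip} give \eqref{goal}.
\end{proof}

\section{Weighted estimates}

We use four standard facts about weights (see \cite[Chapter 7]{Gr}). In the first three, $[w]_a\le\omega$ and the constants depend only on $n,a,\omega$.
\begin{itemize}
\item[(W1)] There are $C,\vartheta>0$ such that $w(E)\le C(|E|/|Q|)^\vartheta w(Q)$ for all cubes $Q$ and all measurable $E\subset Q$.
\item[(W2)] If $a>1$, then $\cM$ is bounded on $L^a_w$, and $h\mapsto\cM(hw)/w$ is bounded on $L^{a'}_w$, where $a'=a/(a-1)$.
\item[(W3)] If $a>1$, then $[w]_{\bar a}\le C$ for some $\bar a\in(1,a)$.
\item[(W4)] If $0<\theta<1$ and $0<\cM h<\infty$ a.e., then $[(\cM h)^\theta]_1\le C(n,\theta)$.
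\end{itemize}
Note also that $[\min\{w,k\}]_1\le[w]_1$ for every constant $k>0$.

The main result of this section is an $A_1$ estimate at every exponent between $r_*$ and $p$.

\begin{theorem}\label{A1}
Let $\cA$ be as in Theorem \ref{main}, and let $r_*<r<p$ and $\omega\ge1$. There is $\ga=\ga(\data,r,\omega)>0$ such that, if $\Om$ is $(\ga,R_0)$-Reifenberg flat, $[\cA]^{R_0}\le\ga$, and $u\in W^{1,r}_0(\Om)$ solves \eqref{pde}, then
\[
\int_\Om|\nabla u|^rw\,dx\le C\int_\Om|\bff|^rw\,dx\qquad\text{whenever }[w]_1\le\omega.
\]
Here $C=C(\data,r,\omega,\diam(\Om)/R_0)$.
\end{theorem}

\begin{proof}
We may assume that $\diam\Om=1$, $R_0\le1$, $u\not\equiv0$ and $\bff\in L^r$. Fix $s,s_1$ with $r_*<s<s_1<r$. Fix also $\theta\in(p-r,1)$, which is possible because $r>p-1$. Increasing $\omega$, we may assume that it exceeds the constant in (W4). Let $B^*$ be a ball of radius $3$ centered in $\Om$.

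\emph{Step 1.} We prove that, whenever $[w]_1\le\omega$,
\begin{equation}\label{lowerorder}
\int_\Om|\nabla u|^rw\,dx\le C\int_\Om|\bff|^rw\,dx+C\|\nabla u\|_{L^s}^r\,w(B^*).
\end{equation}
By monotone convergence it is enough to treat bounded $w$. All the integrals below are then finite.

Let $\ep\in(0,1)$, and take $L,N,\ga$ from Proposition \ref{local}. Put
\[
O_\la=\{\cM_s(\nabla u)>\la\},\qquad\mathcal H=\ep\cM_{s_1}(\nabla u)+\ga^{-1}\cM_s\bff,\qquad N_1=N+3^n.
\]
The set $O_\la$ is open, and $|O_\la|\le C\la^{-s}\|\nabla u\|_{L^s}^s$. Let $\la_0=C_0\|\nabla u\|_{L^s}$. We choose $C_0=C_0(n,L,R_0)$ so large that $O_{\la_0}\subset B^*$ and every cube in $O_{\la_0}$ has diameter at most $R_0/(6L)$. We claim that
\begin{equation}\label{goodlambda}
w(O_{N_1\la})\le C_1\ep^\vartheta w(O_\la)+w(\{\mathcal H>\la\})\qquad\text{for }\la\ge\la_0,
\end{equation}
where $C_1$ and $\vartheta$ depend only on $n$ and $\omega$.

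Decompose $O_\la$ into Whitney cubes. Let $Q$ be one of them that meets $\{\mathcal H\le\la\}$. There is $x_Q\notin O_\la$ with $\dist(x_Q,Q)\le4\diam Q$. The ball $B$ concentric with $Q$ and of radius $6\diam Q$ contains $Q$ and $x_Q$. It therefore satisfies the hypotheses of Proposition \ref{local}.

If a ball $B'$ meets $Q$ and is not contained in $B$, then $x_Q\in3B'$, and so $\langle\nabla u\rangle_{s,B'}\le3^n\la$. By Minkowski's inequality it follows that
\[
Q\cap O_{N_1\la}\subset\big\{\cM_s\big((|\nabla u|-N\la)_+\chi_B\big)>\la\big\}.
\]
The weak type $(1,1)$ inequality and Proposition \ref{local} give $|Q\cap O_{N_1\la}|\le C(n)\ep|Q|$. We apply (W1) and sum over these cubes. The remaining cubes lie in $\{\mathcal H>\la\}$, so \eqref{goodlambda} follows.

Let $\mathcal I=\int_{\la_0}^\infty r\la^{r-1}w(O_\la)\,d\la$. By \eqref{goodlambda} and (W2),
\begin{multline*}
\mathcal I\le(N_1\la_0)^rw(B^*)+C_1N_1^r\ep^\vartheta\,\mathcal I\\
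+C_2N_1^r\Big(\ep^r\int_\Om|\nabla u|^rw\,dx+\ga^{-r}\int_\Om|\bff|^rw\,dx\Big),
\end{multline*}
where $C_2=C_2(n,r,s,s_1,\omega)$. Also $\int_\Om|\nabla u|^rw\le\la_0^rw(B^*)+\mathcal I$. Choose $\ep$ so that $N_1^r(C_1\ep^\vartheta+C_2\ep^r)\le1/2$. This fixes $\ga$, independently of $R_0$, and \eqref{lowerorder} follows by absorption.

\emph{Step 2.} We prove that
\begin{equation}\label{unweighted}
\|\nabla u\|_{L^s}\le C\|\bff\|_{L^r}.
\end{equation}
By scaling we may assume that $\|\nabla u\|_{L^s}=1$. We must then bound $\delta=\|\bff\|_{L^r}$ from below. For $T>1$ put
\[
w_T=\min\{\cM(\nabla u),T\}^\theta,\qquad O=\{\cM(\nabla u)>T\},\qquad\mathcal J=\int_O\cM(\nabla u)^r\,dx.
\]
By (W4), $[w_T]_1\le\omega$. By H\"older's inequality and the maximal theorem, $w_T(B^*)\le C$. Hence (W2) and \eqref{lowerorder} give
\[
\mathcal J\le T^{-\theta}\int_{\RR^n}\cM(\nabla u)^rw_T\,dx\le CT^{-\theta}\int_\Om|\nabla u|^rw_T\,dx\le C(\delta^r+T^{-\theta}).
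\]
Since $\ga<1/2$, Lemma \ref{truncation} applies in $\Om$ with $c=c(n,R_0)$. Testing \eqref{pde} with the truncation of $u$ at level $T$, we get
\[
\int_{\Om\setminus O}|\nabla u|^p\,dx\le CT\int_O|\nabla u|^{p-1}\,dx+CT\delta^{p-1}\le CT^{p-r}\mathcal J+CT\delta^{p-1}.
\]
Splitting $\|\nabla u\|_{L^s}$ over $\Om\cap O$ and $\Om\setminus O$, we conclude that
\[
1\le C(\delta^r+T^{-\theta})^{1/r}+C\big(T^{p-r}\delta^r+T^{p-r-\theta}+T\delta^{p-1}\big)^{1/p}.
\]
As $\theta>p-r$, we can fix $T$ so that the right-hand side is at most $1/2$ when $\delta=0$. Thus $\delta$ is bounded from below, which proves \eqref{unweighted}.

Finally, the $A_1$ condition gives $\|\bff\|_{L^r}^r\,w(B^*)\le\omega|B^*|\int_\Om|\bff|^rw\,dx$. The theorem now follows from \eqref{lowerorder} and \eqref{unweighted}.
\end{proof}

Theorem \ref{main} follows by the iteration algorithm of Rubio de Francia (see \cite{CMP}). We give the details, since $\ga$ depends on the $A_1$ constant.

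\begin{proof}[Proof of Theorem \ref{main}]
By (W3), $[w]_{\bar a}\le C$ for some $1<\bar a<q/r_*$. Decreasing $r$, we may assume that $r_*<r<p$ and that $q_0:=\bar ar<q$. Let $q_1=2q-q_0$. By (W2), the operator $\mathcal Sh=\cM(hw)/w$ is bounded on $L^{(q_i/r)'}_w$ for $i=0,1$. Let $\Theta=\Theta(\data,q,r,\omega)\ge1$ bound both norms. We take $\ga$ from Theorem \ref{A1}, with $2\Theta$ in place of $\omega$.

Let $\la>0$ be such that $E=\{x\in\Om:|\nabla u|>\la\}$ has positive measure, and put $H=\sum_{j\ge0}(2\Theta)^{-j}\mathcal S^j\chi_E$. Then
\[
H\ge\chi_E,\qquad\|H\|_{L_w^{(q_i/r)'}}\le2w(E)^{1-r/q_i},\qquad\cM(Hw)\le2\Theta Hw.
\]
In particular, $[Hw]_1\le2\Theta$. Write $\bff_0=\bff\chi_{\{|\bff|>\la\}}$ and $\bff_1=\bff-\bff_0$. Theorem \ref{A1} and H\"older's inequality give
\[
\la^rw(E)\le C\int_\Om|\bff|^rHw\,dx\le C\sum_{i=0,1}\|\bff_i\|_{L^{q_i}_w}^r\,w(E)^{1-r/q_i}.
\]
Keeping the larger of the two terms, we deduce that
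\[
w(E)\le C\la^{-q_0}\int_{\{|\bff|>\la\}}|\bff|^{q_0}w\,dx+C\la^{-q_1}\int_{\{|\bff|\le\la\}}|\bff|^{q_1}w\,dx.
\]
For $k\in\mathbb Z$ let $x_k=2^{kq}w(\{|\nabla u|>2^k\})$ and $y_k=2^{kq}w(\{|\bff|>2^k\})$. The last bound yields
\[
x_k\le C\sum_{j\in\mathbb Z}2^{-(q-q_0)|j-k|}y_j.
\]
Convolution with this kernel is bounded on $\ell^{t/q}(\mathbb Z)$ for all $0<t\le\infty$. The $\ell^{t/q}$ quasinorms of $(x_k)$ and $(y_k)$ are comparable to $\|\nabla u\|_{L_w(q,t)}^q$ and $\|\bff\|_{L_w(q,t)}^q$, respectively. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{morrey}]
We use the weights of \cite{MP,AP}. Given $z\in\Om$ and $0<R\le\diam\Om$, let $w(x)=\min\{1,(R/|x-z|)^{n-\theta/2}\}$. Then $[w]_1\le C(n,\theta)$ and
\[
\chi_{B_R(z)}\le w\le C\sum_{k\ge0}2^{-k(n-\theta/2)}\chi_{B_{2^kR}(z)}.
\]
With $\alpha=\min\{1,t/q\}$, the quantity $\|\bff\|_{L_w(q,t)}^{q\alpha}$ is subadditive in $w$. Theorem \ref{main} therefore gives
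\[
\|\nabla u\|_{L(q,t)(B_R(z)\cap\Om)}^{q\alpha}\le C\sum_{k\ge0}\Big(2^{-k(n-\theta/2)}(2^kR)^{n-\theta}\|\bff\|^q_{\mathcal L^\theta(q,t)(\Om)}\Big)^\alpha.
\]
Summing the geometric series completes the proof.
\end{proof}

\appendix
\section{Proof of Theorem \ref{sharp}}

\emph{Step 1: the root of \eqref{root}.} On $(\max\{1,p-1\},p)$, the function
\[
p\log\frac r{p-r}-(p-2)\log\frac{r-1}{r-p+1}
\]
has derivative $\frac{p^2}{r(p-r)}+\frac{(p-2)^2}{(r-1)(r-p+1)}>0$ and runs from $-\infty$ to $+\infty$. Let $r$ be its unique zero, and define $b$ by the first formula below. Equation \eqref{root} is then equivalent to the second:
\begin{equation}\label{b}
b=\frac{r(r-p+1)}{(p-r)(r-1)},\qquad b^{p-1}=\frac{(p-r)(r-p+1)}{r(r-1)}.
\end{equation}
These formulas give
\[
\frac{p-1}{1+b^{p-1}}+\frac b{1+b}=\frac{r(r-1)}{2r-p}+\frac{r(r-p+1)}{2r-p}=r.
\]
Hence $r\le r_p$.

\emph{Step 2: $r_*(p,1)\le r$.} For $x>0$ let
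\[
\varphi_\pm(x)=x^{-r}\Big[\frac{x^p}{p-r}+\frac br\mp\Big(\frac x{r-1}-\frac{bx^{p-1}}{r-p+1}\Big)\Big].
\]
Then $\varphi_\pm'(x)=x^{-r-1}(x\mp b)(x^{p-1}\pm1)$. So $\varphi_+$ is smallest at $x=b$, and $\varphi_-$ is smallest at $x=1$. By \eqref{b},
\begin{align*}
\varphi_+(b)&=b^{1-r}\Big[\frac{b^{p-1}}{(p-r)(r-p+1)}-\frac1{r(r-1)}\Big]=0,\\
\varphi_-(1)&=(p-1)\Big[\frac1{(p-r)(r-1)}-\frac b{r(r-p+1)}\Big]=0.
\end{align*}
Therefore
\[
\Big|\frac x{r-1}-\frac{bx^{p-1}}{r-p+1}\Big|\le\frac{x^p}{p-r}+\frac br\qquad\text{for }x\ge0.
\]
Substitute $x=\mu t$ with $\mu=b(p-r)/(r-p+1)$, and multiply by $(r-1)/\mu$. With $\beta=(r-1)\mu^{p-1}/(p-r)$, the result is
\[
|t-\beta t^{p-1}|-\beta t^p\le\frac{(r-1)(r-p+1)}{r(p-r)}=\frac{p-1}{r(p-r)}-1\qquad\text{for }t\ge0.
\]
Since $\cC_1$ is the graph of $\xi\mapsto|\xi|^{p-2}\xi$, the right-hand side is an upper bound for $\kappa(p,1)$. By \eqref{rstar}, $r_*(p,1)\le r$.

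\emph{Step 3: counterexamples.} Now let $b>0$ be arbitrary, and let
\[
0<q\le q_b:=\frac{p-1}{1+b^{p-1}}+\frac b{1+b}.
\]
We show that \eqref{bound} fails for the $p$-Laplacian in $B_1$ with $w\equiv1$. The laminate is that of \cite{CT,S}. We recall it in order to cover all dimensions and the end-point $q=q_b$.

A laminate of finite order is obtained from a Dirac mass by finitely many splittings of an atom into two rank-one connected atoms with the same barycenter. Let $\nu$ be such a laminate on $2\times n$ matrices, with barycenter $0$. By \cite[Lemma 3.2]{MS}, there is a sequence of uniformly Lipschitz maps $(u,v):B_1\to\RR^2$, vanishing on $\partial B_1$, whose gradients converge in distribution to $\nu$. For each such map, $W=(\partial_2v,-\partial_1v,0,\dots,0)$ is divergence free. Thus $u$ solves \eqref{pde} with
\[
|\bff|^{p-2}\bff=|\nabla u|^{p-2}\nabla u-W.
\]
Identify $(x,y)\in\RR^2$ with the matrix whose rows are $xe_1$ and $ye_2$. Horizontal and vertical segments then have rank one. If $\nu$ is supported on such matrices, \eqref{bound} would imply
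\begin{equation}\label{laminate}
\int|x|^q\,d\nu\le C\int\big||x|^{p-2}x-y\big|^{\frac q{p-1}}\,d\nu.
\end{equation}

Let $\Gamma=\{y=|x|^{p-2}x\}$ and $X_j=(bj,-j^{p-1})$. Split $0$ into $\pm(b,0)$, and split $(b,0)$ into $(b,b^{p-1})\in\Gamma$ and $X_1$. For $j=1,\dots,J-1$, split $X_j$ into $(bj,(bj)^{p-1})\in\Gamma$ and $(bj,-(j+1)^{p-1})$. Then split the latter point into $(-(j+1),-(j+1)^{p-1})\in\Gamma$ and $X_{j+1}$. Treat $-(b,0)$ symmetrically.

If $\pi_j$ is the mass that reaches $X_j$, then
\[
\frac{\pi_{j+1}}{\pi_j}=\frac{(bj)^{p-1}+j^{p-1}}{(bj)^{p-1}+(j+1)^{p-1}}\cdot\frac{bj+j+1}{(b+1)(j+1)}=1-\frac{q_b}j+O(j^{-2}).
\]
Hence $\pi_j$ is comparable to $j^{-q_b}$. At step $j$, a mass comparable to $j^{-q_b-1}$ is left on $\Gamma$, at points where $|x|$ is comparable to $j$. The only atoms outside $\Gamma$ are $\pm X_J$. Thus \eqref{laminate} gives
\[
\sum_{j=1}^{J-1}j^{q-q_b-1}\le CJ^{q-q_b}.
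\]
This is false for large $J$, both when $q<q_b$ and when $q=q_b$.

\emph{Step 4: conclusion.} For every $\ga>0$, the unit ball is $(\ga,R_0)$-Reifenberg flat if $R_0$ is small enough. Theorem \ref{main} and Step 3 therefore show that $q_b\le r_*(p,1)$ for all $b>0$. Together with Steps 1 and 2, this gives
\[
r\le r_p\le r_*(p,1)\le r.
\]
This proves (i), and it shows that the supremum in \eqref{rp} is attained.

The sufficiency in (ii) is now contained in Theorem \ref{main}. For the necessity, Step 3 shows that $q>r_p$. Suppose that $a>q/r_p$. We use the extrapolation theorem \cite[Theorem 3.9]{CMP}: if a family of pairs $(\phi,h)$ of nonnegative functions satisfies $\int\phi^aw\le C\int h^aw$ for all $w\in A_a$, with $C$ controlled by $[w]_a$, then $\int\phi^\sigma\le C\int h^\sigma$ for every $\sigma>1$. Apply it to the pairs $(|\nabla u|^{q/a},|\bff|^{q/a})$ of Step 3, with $\sigma=ar_p/q>1$. We obtain the unweighted bound with exponent $r_p$, which contradicts Step 3. \qed

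\end{document}
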